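\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Fl}{\operatorname{Fl}}

\begin{document}

\title[Best simultaneous rational approximation]{Best simultaneous rational approximation of multivalued functions and Angelesco systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

In this paper we find the exact geometric rate at which a system of analytic functions can be approximated, on a given compact set, by rational functions with a common denominator. We do this for all systems of multivalued functions with a polar set of singularities, algebraic functions among them, and for Angelesco systems of Markov functions. In the first case matrix functions are covered as well.

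For one function the answer is classical. In \cite{Gon}, A. A. Gonchar considered a Markov function whose measure has positive density almost everywhere on an interval $K$. He showed that the least error $\rho_n$ of approximation of degree $n$ on another interval $E$ satisfies $\rho_n^{1/n}\to\exp(-2/\cp(E,K))$. O. G. Parfenov \cite{Par} and V. A. Prokhorov \cite{Pro} proved that this quantity bounds the lower limit for every function analytic off $K$.

Building on the work of H. Stahl \cite{St}, A. A. Gonchar and E. A. Rakhmanov \cite{GR87} obtained the same limit for multivalued functions, $K$ being the cut of least capacity that makes the function single-valued. This result is known as the $\rho^2$-theorem. See \cite{Rak} for a survey and \cite{BSY} for the behavior of the poles.

For systems, the known rates refer to particular constructions. Hermite-Pad\'e approximants of Angelesco systems were studied in \cite{GR81}. Their linear and non-linear Fourier-Pad\'e approximants were studied by M. Bello-Hern\'andez, G. L\'opez Lagomasino, and J. M\'{\i}nguez-Ceniceros in \cite{BLM}. Results of this kind bound the least error only from above. To our knowledge, neither the value nor the existence of $\lim\rho_n^{1/n}$ had been established for the two classes of systems treated here. The cut of least capacity no longer gives the answer, because the rate depends on the linear relations between the jumps of the functions. We replace it with an extremal problem for flags of subspaces.

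Let $E\subset\overline{\C}$ be a finite union of disjoint continua, none of them a point, whose complement $D$ is a domain. Let $F$ be a $p\times q$ matrix function holomorphic in a neighborhood of $E$, and put $N=p+q$. The multiplicity of a pole of a meromorphic matrix function is the highest order of that pole among its minors of all sizes. The (McMillan) degree of a rational matrix function is the number of its poles in $\overline\C$. Set
\[
\rho_n=\rho_n(F,E)=\inf\Big\{\max_E\|F-R\|:\ \deg R\le n\Big\},
\]
where $\|\cdot\|$ is the operator norm. A system $(f_1,\ldots,f_m)$ is the case $p=m$, $q=1$. Then $\rho_n$ is the least error of simultaneous approximation by fractions $P_1/Q,\ldots,P_m/Q$ with $\deg P_j,\deg Q\le n$.

We write $F\in\mathcal S(E)$ if there is a compact set $A\subset D$ of zero logarithmic capacity such that every germ of $F$ near $\partial D$ continues meromorphically along every path in $D\setminus A$. The number of branches may be infinite. For disjoint compact subsets $K_0,K_1$ of a compact Riemann surface, $\cp(K_0,K_1)$ is the infimum of $\frac1{2\pi}\int|\nabla v|^2$ over the Lipschitz functions equal to $1$ on $K_0$ and to $0$ on $K_1$.

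Let $\gr F(z)=\{(a,F(z)a):a\in\C^q\}\subset\C^N$. A \emph{flag system} for $F$ is a family $(g_k,W_k)$, $k=1,\ldots,N-1$, such that:
\begin{itemize}
\item[i)] $g_k\ge0$ is locally Lipschitz in $D$ and has a finite Dirichlet integral. As $z\to\partial D$, $g_q\to1$ and $g_k\to0$ for $k\ne q$.
\item[ii)] $W_k$ is a holomorphic map of the open set $\{g_k>0\}$ into the Grassmannian of $k$-dimensional subspaces of $\C^N$. If $k<l$, then $W_k\subset W_l$ wherever both are defined.
\item[iii)] $W_q=\gr F$ near $\partial D$.
\end{itemize}
Its energy is
\begin{equation}\label{energy}
\En(g)=\frac1{2\pi}\sum_{k,l=1}^{N-1}a_{k,l}\int_D\nabla g_k\cdot\nabla g_l\,,\qquad a_{k,l}=\min\{k,l\}-\frac{kl}{N}\,.
\end{equation}
The infimum of the energies of all flag systems will be called the \emph{flag capacity} $\Ca(E,F)$. Our main result is the following.

\begin{thm}\label{main}
Let $F\in\mathcal S(E)$. Then
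\[
\lim_{n\to\infty}\rho_n(F,E)^{1/n}=\exp\left(-\frac1{\Ca(E,F)}\right),
\]
where the right-hand side is $0$ if $\Ca(E,F)=0$.
\end{thm}

When $p=q=1$, a flag system amounts to a function $g_1$ and a single-valued continuation of $F$ to $\{g_1>0\}$. Thus $\Ca(E,F)$ is half the least capacity of a cut, and Theorem \ref{main} reduces to the $\rho^2$-theorem. In general, every flag system gives an upper bound for the limit. Those in which only $g_q$ is different from zero yield

\begin{cor}\label{cor1}
If $F\in\mathcal S(E)$ extends meromorphically to the complement of a compact set $K\subset D$, then
\[
\lim_{n\to\infty}\rho_n^{1/n}\le\exp\left(-\Big(\frac1p+\frac1q\Big)\frac1{\cp(E,K)}\right).
\]
\end{cor}

For a basis of a field of algebraic functions, the flag capacity is an ordinary capacity on the Riemann surface. Let $\mathcal R$ be a compact Riemann surface, not necessarily connected, and let $\Pi:\mathcal R\to\overline\C$ be a branched covering with $m+1$ sheets. Let $f_1,\ldots,f_m$ be meromorphic on $\mathcal R$, with $1,f_1,\ldots,f_m$ linearly independent over $\C(z)$. Let $s$ be a holomorphic branch of $\Pi^{-1}$ near $E$ such that $F=(f_1\circ s,\ldots,f_m\circ s)^t$ is holomorphic on $E$.

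\begin{cor}\label{cor2}
With $E^0=s(E)$ and $E^1=\Pi^{-1}(E)\setminus E^0$,
\[
\lim_{n\to\infty}\rho_n^{1/n}=\exp\left(-1/\cp(E^0,E^1)\right).
\]
\end{cor}

This applies to $(f,f^2,\ldots,f^m)$ when $f$ is algebraic of degree $m+1$. If $\mathcal R$ consists of $m+1$ spheres, it gives the rate in a simultaneous version of Zolotarev's problem. Namely, if $E$ has components $E_0,\ldots,E_m$, the characteristic functions of $E_1,\ldots,E_m$ are approximated at the rate $\exp(-1/\sum_{j=0}^m\cp(E_j,E\setminus E_j))$.

We now turn to the setting of \cite{BLM}, where no analytic continuation is available. Let $\Delta_0,\ldots,\Delta_m$ be disjoint compact intervals of the real line. For $j=1,\ldots,m$, let $\sigma_j$ be a measure with support $\Delta_j$ and let $\widehat\sigma_j(z)=\int(z-t)^{-1}d\sigma_j(t)$. Denote by $G$ the Green function of $\overline\C\setminus\Delta_0$, and set
\begin{equation}\label{w}
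w=\min\sum_{j,k=1}^m(1+\delta_{j,k})\iint G(t,t')\,d\lambda_j(t)\,d\lambda_k(t').
\end{equation}
The minimum is over positive measures $\lambda_j$ on $\Delta_j$ whose masses add up to $1$. The individual masses are not prescribed. For the class {\bf Reg} of regular measures, see \cite{ST}.

\begin{thm}\label{ang}
Let $\sigma_1,\ldots,\sigma_m\in\mbox{\bf Reg}$ and $F=(\widehat\sigma_1,\ldots,\widehat\sigma_m)^t$. Then
\[
\lim_{n\to\infty}\rho_n(F,\Delta_0)^{1/n}=e^{-w}.
\]
\end{thm}

Let $I$ denote the Green energy and $\lambda=\sum\lambda_j$. The sum in (\ref{w}) is $I(\lambda)+\sum I(\lambda_j)$. If $m\ge2$, then $I(\lambda)/m<\sum I(\lambda_j)$ by strict convexity, and $\sum I(\lambda_j)<I(\lambda)$ when $\lambda$ charges two of the intervals. This gives

\begin{cor}\label{cor3}
If $m\ge2$ and $K=\Delta_1\cup\cdots\cup\Delta_m$, then
\[
\frac{1+1/m}{\cp(\Delta_0,K)}<w<\frac{2}{\cp(\Delta_0,K)}\,.
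\]
\end{cor}

Thus neither the scalar formula nor the bound in Corollary \ref{cor1} is the true rate for such systems.

To prove Theorem \ref{main}, we encode the approximation problem in a flat Hermitian metric obtained by Wiener-Masani factorization \cite{WM} (compare \cite{Don}). We then compare this metric with a harmonic map into a building over a field of meromorphic functions. The idea that degenerating metrics are governed by harmonic maps into buildings appears in WKB analysis \cite{KNPS}. The existence and regularity theory that we use is due to N. Korevaar and R. Schoen \cite{KS} and to C. Breiner, B. Dees, and C. Mese \cite{BDM}, who extended the theorem of M. Gromov and R. Schoen \cite{GS}. The proof of Theorem \ref{ang} follows Parfenov's idea of estimating products of singular numbers.

Theorem \ref{main} and Corollary \ref{cor2} are proved in Section \ref{s2}, and Theorem \ref{ang} in Section \ref{s3}. In Section \ref{s4} we derive from \cite{KS} and \cite{BDM} the form of their results stated in Lemma \ref{harm}.

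\section{Proof of Theorem \ref{main}}\label{s2}

After a M\"obius transformation we may suppose that $\infty\in E$. We also suppose that $A\neq\emptyset$, and we write $\Ca=\Ca(E,F)$. The letter $C$ stands for constants that do not depend on the parameters $T,\nu,\varepsilon$ introduced below.

For each component $E_i$ of $E$, let $w_i$ map $\overline\C\setminus E_i$ conformally onto the unit disk $\D$. Fix $r<1$ so close to $1$ that the annuli $U_i=\{r<|w_i|<1\}$ lie in $D$ and have disjoint closures that do not meet $A$. We also require $F$ to be holomorphic on the closure of $E\cup U$, where $U=\bigcup U_i$. Put
\[
\varphi=\frac{\log|w_i|}{\log r}\quad\mbox{on }U_i,\qquad\varphi=1\quad\mbox{on }D\setminus U.
\]
This function is superharmonic in $D$, harmonic in $U$, and tends to $0$ at $\partial D$.

If $u$ is harmonic in $\{\varphi<t\}$ and tends to $0$ at $\partial D$, its mean on the circle $|w_i|=\varrho$ has the form $c_i\log(1/\varrho)$. We call $\Fl(u)=\sum c_i$ the flux of $u$. By Green's formula,
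\begin{equation}\label{flux}
\Fl(u)=\frac1{2\pi}\int_D\nabla\psi\cdot\nabla u=-\frac1{2\pi}\int_D u\,\Delta\psi
\end{equation}
whenever $\psi$ is a piecewise smooth function of $\varphi$ that vanishes at $\varphi=0$ and equals $1$ for $\varphi\ge t'$, with $t'<t$.

Next, we describe the space of weighted flags. Given a field $L$, consider functions $\omega:L^N\setminus\{0\}\to\R$ such that
\begin{equation}\label{ultra}
\omega(a\xi)=\omega(\xi)\quad(a\in L\setminus\{0\}),\qquad\omega(\xi+\eta)\le\max\{\omega(\xi),\omega(\eta)\}.
\end{equation}
The sets $\{\omega\le t\}\cup\{0\}$ are subspaces. The values of $t$ at which their dimension jumps, repeated according to the size of the jump, are the \emph{weights} $\mu_1\le\cdots\le\mu_N$ of $\omega$. The numbers $g_k=\mu_{k+1}-\mu_k$ are its \emph{gaps}. If $g_k>0$, the subspace $W_k=\{\omega\le\mu_k\}\cup\{0\}$ has dimension $k$.

Let $\B(L)$ be the set of those $\omega$ whose weights add up to $-q$. To give a point of $\B(L)$ is to give nonnegative gaps and nested subspaces $W_k$ for the positive ones. On $\B(L)$ we have
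\begin{equation}\label{lin}
\sum_i(d\mu_i)^2=\sum_{k,l}a_{k,l}\,dg_k\,dg_l,\qquad\sum_la_{q,l}\,g_l=-(\mu_1+\cdots+\mu_q)-\frac{q^2}N.
\end{equation}

A basis $\xi_1,\ldots,\xi_N$ \emph{splits} $\omega$ if $\omega(\sum a_i\xi_i)=\max\{\omega(\xi_i):a_i\ne0\}$. The points split by a given basis form an \emph{apartment}, with Euclidean coordinates $\omega(\xi_i)$. Any two points lie in a common apartment, and their distance $d$ does not depend on its choice. With this distance $\B(L)$ is the cone over the Tits building of $SL_N(L)$, with vertex $o\equiv-q/N$. It is a Euclidean building, and in particular a complete CAT(0) space; see \cite{KL,Parr}. The following facts are read off in a common apartment.
\begin{itemize}
\item[(a)] $|\omega(\xi)-\omega'(\xi)|\le d(\omega,\omega')$ for all $\xi$, and $|\mu(\omega)-\mu(\omega')|\le d(\omega,\omega')$. The second inequality is an equality if the subspaces of $\omega$ and $\omega'$ together form a flag.
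\item[(b)] If $g_k(\omega)>2d(\omega,\omega')$, then $g_k(\omega')>0$ and $W_k(\omega')=W_k(\omega)$.
\item[(c)] A field extension $L\subset L'$ maps $\B(L)$ isometrically onto a closed convex subset of $\B(L')$.
\end{itemize}

Let $X$ be the universal covering of $D\setminus A$, with covering group $\Gamma$. Let $\K$ be the field of meromorphic functions on $X$, and put $\B=\B(\K)$. The group $\Gamma$ acts on $\K$ by automorphisms, hence on $\B$ by isometries. A \emph{section} over an open set $\Omega\subset D\setminus A$ is a $\Gamma$-equivariant map $x\mapsto\omega_x$ from the preimage of $\Omega$ into $\B$. The weights of a section, and the distance between two sections, are functions on $\Omega$. The energy $\En(\omega)$ is $1/(2\pi)$ times the integral over $\Omega$ of the energy density of \cite{KS}.

Let $\omega$ be a locally Lipschitz section. By (a) and (b), $d(\omega_x,\omega_{x'})=|\mu(x)-\mu(x')|$ for $x'$ near $x$. By (\ref{lin}), $\En(\omega)$ is therefore given by (\ref{energy}), with the integrals taken over $\Omega$. Moreover, $W_k(\omega_x)\subset\K^N$ is locally constant where $g_k>0$. Evaluating it at $x$, we obtain a holomorphic map of $\{g_k>0\}\subset\Omega$ into the Grassmannian, and these maps are nested.

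Since $F\in\mathcal S(E)$, the germ of $F$ at each point $x$ over $U$ extends to a matrix with entries in $\K$. Let $\beta_x\in\B$ be equal to $-1$ on the graph of this matrix and to $0$ off it. Then $\beta$ is a locally constant section over $U$, and $d(\beta,o)=\kappa:=\sqrt{pq/N}$. Let $\omega^*$ be the section over $D\setminus A$ with $g_q=\max\{1-2\varphi,0\}$, $W_q=W_q(\beta)$, and all other gaps zero.

Exhaust $D\setminus A$ by domains $\Omega_\nu\supset\overline U\cap D$ such that $D\setminus\Omega_\nu$ is compact and smoothly bounded. Let $\tau_\nu$ be harmonic in $\Omega_\nu$, equal to $0$ on $\partial D$ and to $1$ on the rest of the boundary, which we call the inner boundary. Since $A$ has zero capacity, $\tau_\nu\to0$ locally uniformly in $D\setminus A$ and $\int|\nabla\tau_\nu|^2\to0$. Sobolev spaces are taken after mapping $D$ conformally onto a bounded domain with analytic boundary.

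\begin{lem}\label{harm}
Among the sections $\omega$ over $\Omega_\nu$ with $d(\omega,\omega^*)\in W^{1,2}_0(\Omega_\nu)$ there is one of least energy, $\omega^\nu$. It is locally Lipschitz, and $d(\omega^\nu,b)$ is subharmonic for each $b\in\B$. There is a relatively closed set $\Sigma\subset\Omega_\nu$ of Hausdorff dimension zero such that every point over $\Omega_\nu\setminus\Sigma$ has a neighborhood which $\omega^\nu$ maps into one apartment, with harmonic coordinates.
\end{lem}

The next lemma disposes of the set $\Sigma$.

\begin{lem}\label{remov}
Let $\Psi$ be locally bounded and upper semicontinuous in a plane domain, and subharmonic off a relatively closed set $\Sigma$ of zero length. Suppose that for each $z_0$ there is $\ell$ such that the mean of $\Psi$ on $|z-z_0|=\varrho$ is at least $\Psi(z_0)-\ell\varrho$ for all small $\varrho$. Then $\Psi$ is subharmonic.
\end{lem}

{\bf Proof.} Take a closed disk $B$ in the domain and a harmonic function $h$, continuous on $B$, with $\Psi\le h$ on $\partial B$. For each $j\ge1$, cover $\Sigma\cap B$ by disks that meet $B$, with centers $c_{i,j}$ and radii $\varrho_{i,j}$, where $\sum_i\varrho_{i,j}\le4^{-j}$. The function
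\[
v(z)=|z|^2+\sum_j2^j\sum_i\varrho_{i,j}\log|z-c_{i,j}|-\mbox{const}
\]
is strictly subharmonic. We choose the constant so that $v\le0$ on $B$.

Suppose that $\Psi-h+\varepsilon v$ has a positive maximum over $B$, at an interior point $z_0$. Then $z_0\in\Sigma$ and $v(z_0)>-\infty$. For each $j$, the point $z_0$ lies in a disk of the $j$th cover, of radius $\varrho$ say. The mean of $v$ on $|z-z_0|=2\varrho$ exceeds $v(z_0)$ by at least $2^j\varrho\log2$. For large $j$ this contradicts the maximality, since $\varepsilon2^j\log2>2\ell$.

Letting $\varepsilon\to0$, we get $\Psi\le h$ almost everywhere in $B$. The hypothesis on the means extends this inequality to every interior point. \hfill$\Box$

The subspaces in a flag system need not continue along all paths. The following lemma shows that this freedom does not lower the energy.

\begin{lem}\label{proj}
Let $\mathcal A\subset\B$ be closed, convex, and $\Gamma$-invariant, and let it contain $o$ and the values of $\beta$. For every flag system $(g_k,W_k)$ there is a bounded, locally Lipschitz section $\omega$ over $D\setminus A$, with values in $\mathcal A$, such that $\En(\omega)\le\En(g)$ and $d(\omega,\beta)\to0$ at $\partial D$.
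\end{lem}

{\bf Proof.} For $x\in X$, let $L_x\supset\K$ be the field of meromorphic germs at $x$. The numbers $g_k(x)$ and the germs of the maps $W_k$ define a point $\widetilde\omega_x\in\B(L_x)$, with weights $\widetilde\mu(x)$. Let $\omega_x$ be the nearest point of $\mathcal A$, which exists by (c). This construction is equivariant.

Take a disk around $x$ on which the functions $g_k$ that are positive at $x$ remain positive. Then $\widetilde\omega_x$ is defined over the field of meromorphic functions on this disk. For $x'$ in the disk, we may therefore regard $\widetilde\omega_x$ as a point of $\B(L_{x'})$. By (c), its nearest point in $\mathcal A$ is still $\omega_x$. Its subspaces are among those of $\widetilde\omega_{x'}$. Projection onto a closed convex subset of a complete CAT(0) space does not increase distances, so (a) gives
\[
d(\omega_x,\omega_{x'})\le|\widetilde\mu(x)-\widetilde\mu(x')|.
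\]
Hence $\omega$ is locally Lipschitz and $\En(\omega)\le\En(g)$. In the same way, $d(\omega_x,o)\le|\widetilde\mu(x)-\mu(o)|$ is bounded, and $d(\omega_x,\beta_x)\le|\widetilde\mu(x)-\mu(\beta)|\to0$ at $\partial D$. \hfill$\Box$

Put $t_0=1/(8\kappa)$ and $V=\{\varphi<t_0\}\subset U$. Let $u_\nu=q+\mu_1+\cdots+\mu_q$, where the $\mu_i$ are the weights of $\omega^\nu$.

\begin{lem}\label{minim}
The sections $\omega^\nu$ have the following properties.
\begin{itemize}
\item[(i)] $d(\omega^\nu,o)\le\kappa(1-\tau_\nu)$ in $\Omega_\nu$, and $d(\omega^\nu,\beta)\le2\kappa\varphi$ in $U$. Over $V$, $g_q\ge1/2$ and $W_q(\omega^\nu)=W_q(\beta)$.
\item[(ii)] $u_\nu$ is harmonic in $V$, $|u_\nu|\le C\varphi$ there, and $\Fl(u_\nu)=\En(\omega^\nu)$.
\item[(iii)] $\En(\omega^\nu)\to\Ca$ as $\nu\to\infty$.
\end{itemize}
\end{lem}

{\bf Proof.} The function $d(\omega^\nu,o)$ is subharmonic and has the same trace as $\kappa(1-\tau_\nu)$, which gives the first inequality. Then $d(\omega^\nu,\beta)$ is subharmonic in $U$, is at most $2\kappa$, and has zero trace on $\partial D$. This gives the second one. In $V$ we get $d(\omega^\nu,\beta)\le1/4$, and (a) and (b) complete the proof of (i).

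We may vary the gaps of $\omega^\nu$, keeping their boundary values, the sets where they are positive, and the subspaces. Add to $g_q$ a small smooth function with compact support in $V$. The first variation shows that $\sum_la_{q,l}g_l$ is harmonic in $V$, and by (\ref{lin}) so is $u_\nu$. The bound for $u_\nu$ follows from (i).

Now take $\psi$ as in (\ref{flux}), with $t=t_0$. Replace $g_k$ by $(1+s)g_k$ for $k\ne q$, and $g_q$ by $(1+s)g_q-s(1-\psi)$. This is admissible for small $|s|$. The derivative of the energy at $s=0$ vanishes, that is,
\[
\En(\omega^\nu)=\frac1{2\pi}\sum_la_{q,l}\int\nabla(1-\psi)\cdot\nabla g_l=\frac1{2\pi}\int\nabla\psi\cdot\nabla u_\nu=\Fl(u_\nu).
\]

To prove (iii), take any flag system and apply Lemma \ref{proj} with $\mathcal A=\B$. Multiplying the gaps of the resulting section by $1-\tau_\nu$ produces a competitor for $\omega^\nu$, with energy at most $\En(g)+o(1)$. Thus $\limsup\En(\omega^\nu)\le\Ca$.

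Conversely, replace each gap $g_k$ of $\omega^\nu$ by $\max\{g_k-\varepsilon,0\}/(1-\varepsilon)$. By (i), the new gaps vanish near the inner boundary. Extended by zero, they define a flag system, whose energy tends to $\En(\omega^\nu)$ as $\varepsilon\to0$. Thus $\Ca\le\En(\omega^\nu)$. \hfill$\Box$

We now introduce the Hermitian norms that carry the approximation problem. For a positive integer $T$ and $z$ in the closure of $E\cup U$, let
\[
M_T(z)=\begin{pmatrix}e^{-T}I_q&0\\-F(z)&I_p\end{pmatrix}.
\]
Then $\|M_T\|\le C$, $\|M_T^{-1}\|\le Ce^T$, and $\det M_T=e^{-qT}$.

Let $\pi:\D\to D$ be a universal covering map. Since $\pi$ omits a continuum, it has nontangential limits almost everywhere, and they lie on $\partial D$. The matrix weight $(M_T^*M_T)\circ\pi$ on the unit circle is bounded and has a bounded inverse. By the Wiener-Masani theorem \cite{WM}, it equals $O_T^*O_T$ almost everywhere, where $O_T$ and $O_T^{-1}$ are bounded holomorphic matrix functions in $\D$. This factor is unique up to multiplication on the left by a constant unitary matrix. The weight is invariant under the covering group of $\pi$, so
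\[
\|\xi\|_{T,z}=|O_T(\zeta)\xi|,\qquad\pi(\zeta)=z,
\]
is a well defined Hermitian norm on $\C^N$ for each $z\in D$. For a matrix $\Xi$ with $N$ rows, $\vol_T(\Xi)$ denotes the square root of the Gram determinant of its columns in this norm. We omit $z$ from the notation when it is clear.

\begin{lem}\label{norms}
These norms have the following properties.
\begin{itemize}
\item[(i)] $C^{-1}e^{-T}|\xi|\le\|\xi\|_T\le C|\xi|$, and $\vol_T(\Xi)=e^{-qT}|\det\Xi|$ for square $\Xi$. If $\Xi(z)$ is holomorphic, then $\log\vol_T(\Xi(z))$ is subharmonic.
\item[(ii)] In $U$, $(Ce^T)^{-\varphi}|M_T\xi|\le\|\xi\|_T\le(Ce^T)^{\varphi}|M_T\xi|$.
\item[(iii)] Given $z_0\in D$ and $\xi_0\in\C^N$, there is a holomorphic map $\xi:D\to\C^N$ with $\xi(z_0)=\xi_0$ and $\|\xi(z)\|_{T,z}\le c(z)\|\xi_0\|_{T,z_0}$. The function $c$ is locally bounded and depends only on $D$ and $z_0$.
\end{itemize}
\end{lem}

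{\bf Proof.} The maximum principle applied to $O_T^{\pm1}$ and $\det O_T^{\pm1}$ gives the first two assertions of (i). The third holds because $\vol_T(\Xi)$ is the Euclidean length of the holomorphic vector of maximal minors of $O_T\Xi$.

On $\pi^{-1}(U)$, let $Z$ be $O_T\,(M_T\circ\pi)^{-1}$ or its inverse. Then $\|Z\|\le Ce^T$. The positive part of $\log\|Z\|-(\varphi\circ\pi)\log(Ce^T)$, extended by zero, is a bounded subharmonic function in $\D$. Its radial limits vanish almost everywhere, since those of $Z$ are unitary. Hence it is zero, which is (ii).

For (iii), assume that $\pi(0)=z_0$. Since $D$ has a Green function, there is a Blaschke product $b$ whose zeros are the points of $\pi^{-1}(z_0)\setminus\{0\}$. Take the Poincar\'e series
\[
\xi(z)=\sum_{\pi(\zeta)=z}\frac{b(\zeta)\,\pi'(0)^2}{b(0)\,\pi'(\zeta)^2}\;O_T(\zeta)^{-1}O_T(0)\xi_0.
\]
Each vector $O_T(\zeta)^{-1}O_T(0)\xi_0$ has norm $\|\xi_0\|_{T,z_0}$ at $z$. The series $\sum|\pi'(\zeta)|^{-2}$ converges locally uniformly, because its terms are subharmonic in $z$ and its integral over a small disk is at most the area of $\D$. \hfill$\Box$

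Let $Y=\binom{0}{I_p}$ and $h_T=-\log\vol_T(Y)$. For an $N\times q$ matrix $\Xi=\binom QP$ with $Q$ square, Hadamard's inequality and Lemma \ref{norms}(i) give
\begin{equation}\label{had}
e^{-qT}|\det Q|\le\vol_T(\Xi)\,e^{-h_T}.
\end{equation}
Equality holds if the columns of $\Xi$ are orthogonal to those of $Y$. The asymptotic behavior of $h_T$ is the heart of the proof.

\begin{thm}\label{asym}
As $T\to\infty$, $h_T/T$ converges locally uniformly in $V$ to a harmonic function $u$ such that $|u|\le C\varphi$ and $\Fl(u)=\Ca$.
\end{thm}

{\bf Proof.} Let $\xi\in\K^N\setminus\{0\}$. The functions $T^{-1}\log\|\xi(x)\|_T$ are subharmonic and locally uniformly bounded on $X$, off the discrete set of zeros and poles of $\xi$. Their upper limit lies in $[-1,0]$. Its upper semicontinuous regularization is subharmonic and coincides with the upper limit almost everywhere. It extends to a subharmonic function $x\mapsto\delta_x(\xi)$ on all of $X$, with values in $[-1,0]$.

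An inequality between subharmonic functions that holds almost everywhere holds everywhere. Hence $\delta_x$ satisfies (\ref{ultra}) for every $x$. By Lemma \ref{norms}(ii),
\begin{equation}\label{bdry}
\delta_x(\xi)\le\beta_x(\xi)+\varphi\qquad\mbox{over }U.
\end{equation}

Fix $\nu$, write $\omega=\omega^\nu$, and set
\[
\Phi(x)=\max_{\xi\neq0}\big(\delta_x(\xi)-\omega_x(\xi)\big).
\]
This is a bounded $\Gamma$-invariant function, so it is defined on $\Omega_\nu$. By (\ref{ultra}), the maximum may be taken over the elements of any basis that splits $\omega_x$.

Let us show that $\Phi$ is subharmonic. Near a point over $\Omega_\nu\setminus\Sigma$, one basis $\xi_i$ splits every $\omega_x$, and the functions $\omega_x(\xi_i)$ are harmonic. So $\Phi$ is subharmonic there. Given an arbitrary point $x_0$, take a basis $\xi_i$ that splits $\omega_{x_0}$. The function
\[
\Phi_0(x)=\max_{\xi\ne0}\big(\delta_x(\xi)-\omega_{x_0}(\xi)\big)=\max_i\big(\delta_x(\xi_i)-\omega_{x_0}(\xi_i)\big)
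\]
is subharmonic. By (a), $|\Phi(x)-\Phi_0(x)|\le d(\omega_x,\omega_{x_0})=O(|x-x_0|)$. Thus $\Phi$ is upper semicontinuous and satisfies the hypothesis of Lemma \ref{remov} on the means. That lemma shows that $\Phi$ is subharmonic.

By (\ref{bdry}) and Lemma \ref{minim}(i), $\Phi\le(1+2\kappa)\varphi$ in $U$. Also $\Phi\le q/N+d(\omega,o)$, so its upper limit at the inner boundary is at most $1$. The maximum principle yields $\Phi\le\tau_\nu$, that is,
\begin{equation}\label{comp}
\delta_x(\xi)\le\omega_x(\xi)+\tau_\nu\qquad\mbox{for all }\xi\ne0.
\end{equation}

Let $S$ be either $\binom{I_q}F$ or $Y$. Near a point $x$ over $V$, its columns span a subspace of $\K^N$. Let $\eta_1,\ldots,\eta_k$ be any basis of this subspace. By Hadamard's inequality, the regularized upper limit of $T^{-1}\log\vol_T(S)$ is at most $\sum\delta(\eta_i)$ almost everywhere near $x$, hence also at $x$. Choose a basis that splits the restriction of $\omega_x$. By (\ref{comp}), the upper limit at $x$ is then at most $k\tau_\nu$ plus the sum of the weights of this restriction.

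In the first case the subspace is $W_q(\omega_x)$, by Lemma \ref{minim}(i), and the weights are $\mu_1,\ldots,\mu_q$. In the second case it is a complement of $W_q(\omega_x)$. Since $g_q>0$, adding a vector of $W_q$ to a vector outside $W_q$ does not change the value of $\omega_x$. So the weights are $\mu_{q+1},\ldots,\mu_N$. Therefore, in $V$,
\[
\limsup_T\frac1T\log\vol_T\binom{I_q}{F}\le u_\nu-q+q\tau_\nu,\qquad\limsup_T\Big(-\frac{h_T}T\Big)\le-u_\nu+p\tau_\nu.
\]
By Hartogs' lemma \cite[Theorem 4.1.9]{Hor}, both bounds hold uniformly on compact sets. From (\ref{had}) we have $h_T\le qT+\log\vol_T\binom{I_q}F$. Hence, for every compact set $K\subset V$,
\[
\limsup_T\max_K|h_T/T-u_\nu|\le N\max_K\tau_\nu.
\]
The right-hand side tends to $0$ as $\nu\to\infty$. So $u_\nu$ and $h_T/T$ converge locally uniformly in $V$ to the same function $u$. Its properties follow from Lemma \ref{minim}(ii) and (iii). \hfill$\Box$

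{\bf Proof of Theorem \ref{main}.} We start with the lower estimate. Suppose that $\deg R\le n$ and $\|F-R\|\le e^{-T}$ on $E$. Let $z_1,\ldots,z_k$, $k\le n$, be the poles of $R$, repeated according to multiplicity, and let $G$ be the Green function of $D$. The maximal minors of $\binom{I_q}R$ are $1$ and, up to sign, the minors of $R$. Therefore
\[
\log\vol_T\binom{I_q}{R(z)}-\sum_jG(z,z_j)
\]
is subharmonic in $D$. On $E$ we have $\|M_T\binom{I_q}R\|\le\sqrt2\,e^{-T}$. By Lemma \ref{norms}(ii) and the maximum principle, the function above is at most $-qT+C$. Together with (\ref{had}), this gives
\[
\sum_jG(z,z_j)\ge h_T(z)-C,\qquad z\in D.
\]
The function $\psi=\min\{2\varphi/t_0,1\}$ is the Green potential of the positive measure $\lambda=-\Delta\psi/(2\pi)$, whose support is a compact subset of $V$. Integrating with respect to $\lambda$, and using Theorem \ref{asym} and (\ref{flux}), we obtain
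\[
n\ge\sum_j\psi(z_j)\ge\int h_T\,d\lambda-C=(\Ca+o(1))\,T.
\]
The term $o(1)$ does not depend on $R$. Hence $\liminf\rho_n^{1/n}\ge\exp(-1/\Ca)$.

For the upper estimate, fix a point $\zeta_i$ in each annulus $V\cap U_i$. At $\zeta_i$, choose $q$ vectors of norm $e^{-T}$ that are orthogonal to each other and to the columns of $Y$. By Lemma \ref{norms}(iii) and Lagrange interpolation, there is a holomorphic $N\times q$ matrix function $\Xi=\binom QP$ in $D$ that has these columns at each $\zeta_i$, and whose columns have norm at most $c(z)e^{-T}$. Here $c$ is locally bounded and independent of $T$. By (\ref{had}),
\[
\log|\det Q|\le-h_T+q\log c\quad\mbox{in }D,\qquad\log|\det Q(\zeta_i)|=-h_T(\zeta_i).
\]
Thus the subharmonic functions $T^{-1}\log|\det Q|+u$ are at most $o(1)$, locally uniformly in $V$, and tend to $0$ at one point of each component. By the compactness theorem for subharmonic functions \cite[Theorem 4.1.9]{Hor} and the maximum principle,
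\begin{equation}\label{L1}
T^{-1}\log|\det Q|\to-u\qquad\mbox{in }L^1_{\rm loc}(V).
\end{equation}

Fix $\varepsilon<t_0/4$. Let $\psi\ge0$ be a smooth function of $\varphi$ that vanishes for $\varphi\le\varepsilon/2$ and equals $1$ for $\varphi\ge\varepsilon$. By (\ref{L1}) and (\ref{flux}), the number of zeros of $\det Q$ in $\{\varphi\ge\varepsilon\}$ is at most
\begin{equation}\label{count}
\frac1{2\pi}\int\log|\det Q|\,\Delta\psi=(\Ca+o(1))\,T.
\end{equation}

Since $u$ is harmonic, (\ref{L1}) also shows that $\det Q$ has $o(T)$ zeros $a$ with $\varepsilon/2\le\varphi(a)\le3\varepsilon$. In each annulus, divide $\det Q$ by the corresponding factors $w_i-w_i(a)$, and call the quotient $H$. The harmonic functions $T^{-1}\log|H|$ tend to $-u$ in $L^1$, hence uniformly on $\{\varepsilon\le\varphi\le2\varepsilon\}$. The average over $t\in[\varepsilon,2\varepsilon]$ of $\sum_a\log\big|r^t-|w_i(a)|\big|$, taken over all the annuli, is $o(T)$. Consequently, for large $T$ there is $t\in[\varepsilon,2\varepsilon]$ such that
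\[
|\det Q|\ge e^{-C\varepsilon T}\qquad\mbox{on }\{\varphi=t\}.
\]
On these curves, Lemma \ref{norms}(ii) gives $\|Q\|\le e^{3\varepsilon T}$ and $\|P-FQ\|\le e^{-T+3\varepsilon T}$ for large $T$. Since $\|Q^{-1}\|\le\|Q\|^{q-1}/|\det Q|$, we get
\begin{equation}\label{curve}
\|F-PQ^{-1}\|\le e^{-(1-C\varepsilon)T}\qquad\mbox{on }\{\varphi=t\}.
\end{equation}

Let $R$ be $F(\infty)$ plus the sum of the principal parts of $PQ^{-1}$ at its poles in $\{\varphi>t\}$. Each minor of $PQ^{-1}$ is, up to sign, a maximal minor of $\Xi$ divided by $\det Q$. Adding a holomorphic matrix does not change the multiplicity of a pole. So (\ref{count}) gives $\deg R\le(\Ca+o(1))T$. By Cauchy's formula,
\begin{equation}\label{cauchy}
F(z)-R(z)=\frac1{2\pi i}\int_{\partial\{\varphi>t\}}\frac{(F-PQ^{-1})(\zeta)}{z-\zeta}\,d\zeta,\qquad z\in E.
\end{equation}
For fixed $\varepsilon$, the contour has bounded length and stays at a positive distance from $E$. Taking for $T$ the integer part of $n/(\Ca+\varepsilon)$, we conclude from (\ref{curve}) and (\ref{cauchy}) that
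\[
\limsup_n\rho_n^{1/n}\le\exp\Big(-\frac{1-C\varepsilon}{\Ca+\varepsilon}\Big).
\]
It remains to let $\varepsilon\to0$. \hfill$\Box$

\begin{rem}
If $D$ is a disk, the lower estimate applies equally to any $R$ that is meromorphic in $D$, with at most $n$ poles, and bounded near $\partial D$. One only has to use radial limits in the maximum principle. By the matrix Adamyan-Arov-Krein theorem \cite[Chapter 4]{Pel}, the least error in this larger class is the singular number $s_n$ of the block Hankel operator with symbol $F$. Since $s_n\le\rho_n$, we also have $s_n^{1/n}\to\exp(-1/\Ca(E,F))$.
\end{rem}

{\bf Proof of Corollary \ref{cor2}.} Let $A\subset D$ be a finite set that contains the critical values of $\Pi$ lying in $D$. The projection $X\to D\setminus A$ has $N=m+1$ lifts $\zeta_i:X\to\mathcal R$. By the linear independence, the vectors $\xi_i=(1,f_1,\ldots,f_m)^t\circ\zeta_i$ form a basis of $\K^N$. The group $\Gamma$ permutes them. So their apartment $\mathcal A$ satisfies the hypotheses of Lemma \ref{proj}.

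The formula $v(\zeta_i(x))=-\omega_x(\xi_i)$ identifies the sections with values in $\mathcal A$ with the functions $v$ on $\Pi^{-1}(D\setminus A)$ whose sum over each fiber is $1$. Under this identification $\En(\omega)=\frac1{2\pi}\int|\nabla v|^2$. The condition $d(\omega,\beta)\to0$ says that $v\to1$ at $E^0$ and $v\to0$ at $E^1$. Finite sets are removable for bounded functions with a finite Dirichlet integral, so Lemma \ref{proj} gives $\Ca\ge\cp(E^0,E^1)$.

Conversely, let $v$ be the harmonic function on $\Pi^{-1}(D)$ with these boundary values. Its sums over the fibers equal $1$, by the maximum principle. Multiply the gaps of the corresponding section by a cutoff function that vanishes near $A$, equals $1$ near $\partial D$, and has a small Dirichlet integral. This gives flag systems with energy arbitrarily close to $\cp(E^0,E^1)$. Now apply Theorem \ref{main}. \hfill$\Box$

\section{Proof of Theorem \ref{ang}}\label{s3}

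Let $\chi$ map $\overline\C\setminus\Delta_0$ conformally onto $\D$, with $\chi(\infty)=0$ and real values on the real axis. Take $r\le1$ so close to $1$ that $D_r=\{|\chi|<r\}$ contains $K=\Delta_1\cup\cdots\cup\Delta_m$, and put $y=\chi/r$. On $K\times K$, the Green function of $D_r$ is
\[
G_r(t,t')=\log\left|\frac{1-y(t)y(t')}{y(t)-y(t')}\right|.
\]
Let $w_r$ be the minimum (\ref{w}) for this kernel. As $r\to1$, $G_r-G\to0$ uniformly on $K\times K$, so $w_r\to w_1=w$.

Regard $F$ as a function of $y$ on the unit circle. Its Hankel form on $H^2\times(H^2)^m$ is
\[
\frac1{2\pi i}\int_{|y|=1}u\sum_jv_j\widehat\sigma_j\,dy=\sum_j\int u(y(t))\,v_j(y(t))\,y'(t)\,d\sigma_j(t).
\]
Let $s_0(r)\ge s_1(r)\ge\cdots$ be its singular numbers. By the matrix Adamyan-Arov-Krein theorem \cite[Chapter 4]{Pel}, $s_n(r)$ is the distance in $L^\infty(\partial D_r)$ from $F$ to the vector functions that are meromorphic in $D_r$, have at most $n$ poles, and are bounded near the boundary. Therefore
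\begin{equation}\label{aak}
s_n(1)\le\rho_n\le c_r\,s_n(r),\qquad r<1,
\end{equation}
with $c_r$ independent of $n$. For the second inequality, move a point of $\Delta_0$ to infinity and take principal parts, as in (\ref{cauchy}).

\begin{thm}\label{sing}
Under the hypotheses of Theorem \ref{ang}, $s_n(r)^{1/n}\to e^{-w_r}$ for each $r$ as above.
\end{thm}

{\bf Proof.} For $t\in K$, let $k_t(\zeta)=(1-y(t)\zeta)^{-1}$, which is a reproducing kernel of $H^2$. The numbers $s_n=s_n(r)$ are the singular numbers of the operator $\mathcal H:H^2\to(H^2)^m$ with components $\int\langle\,\cdot\,,k_t\rangle k_t\,y'(t)\,d\sigma_j(t)$. Hence $s_0\cdots s_{n-1}=\|\wedge^n\mathcal H\|$.

For ${\bf t}=(t_1,\ldots,t_n)\in K^n$, put $k({\bf t})=k_{t_1}\wedge\cdots\wedge k_{t_n}$. Cauchy's determinant formula gives
\begin{equation}\label{cdet}
\langle k({\bf t}),k({\bf t}')\rangle=\frac{\prod_{a<b}(y(t_a)-y(t_b))(y(t'_a)-y(t'_b))}{\prod_{a,b}(1-y(t_a)y(t'_b))}\,.
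\end{equation}
In particular, $\|k({\bf t})\|=\exp\big(-\sum_{a<b}G_r(t_a,t_b)+O(n)\big)$.

The space $\wedge^n(H^2)^m$ is the orthogonal sum of the spaces $\bigotimes_j\wedge^{n_j}H^2$ over the multi-indices ${\bf n}=(n_1,\ldots,n_m)$ with $n_1+\cdots+n_m=n$. The component of $\wedge^n\mathcal H$ with index ${\bf n}$ is
\begin{equation}\label{wedge}
\frac1{n_1!\cdots n_m!}\int\langle\,\cdot\,,k({\bf t})\rangle\;k({\bf t}^1)\otimes\cdots\otimes k({\bf t}^m)\prod_ay'(t_a)\;d\sigma^{\bf n}({\bf t}),
\end{equation}
where ${\bf t}=({\bf t}^1,\ldots,{\bf t}^m)\in\prod_j\Delta_j^{n_j}$ and $\sigma^{\bf n}=\bigotimes_j\sigma_j^{\otimes n_j}$.

Let $\Lambda_n$ be the maximum of $\|k({\bf t})\|\prod_j\|k({\bf t}^j)\|$ over all ${\bf n}$ and ${\bf t}$. Up to a term $O(n)$, $-\log\Lambda_n$ is the least value of $\sum_{a<b}\mathcal G(t_a,t_b)$ on $K^n$. Here $\mathcal G=2G_r$ for points of the same interval, and $\mathcal G=G_r$ otherwise. This kernel is symmetric and lower semicontinuous, and the least $\mathcal G$-energy of a probability measure on $K$ is $w_r$. The Fekete-Choquet theorem \cite[Theorem 4.2.2]{BHS} gives $\Lambda_n=\exp(-w_rn^2/2+o(n^2))$. From (\ref{wedge}), $\|\wedge^n\mathcal H\|\le e^{O(n)}\Lambda_n$.

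For the opposite inequality, let ${\bf n}$ and ${\bf t}_*$ attain the maximum. Apply (\ref{wedge}) to $k({\bf t}_*)$, and take the scalar product with $\bigotimes_jk({\bf t}_*^j)$. The integrand becomes
\[
\Theta({\bf t})=\langle k({\bf t}_*),k({\bf t})\rangle\prod_j\langle k({\bf t}^j),k({\bf t}^j_*)\rangle\prod_ay'(t_a).
\]
By (\ref{cdet}), the differences of points from the same interval occur squared, and all the other factors have constant sign. Hence
\[
\Lambda_n\,\|\wedge^n\mathcal H\|\ge\frac1{n!}\int|\Theta|\,d\sigma^{\bf n},\qquad|\Theta({\bf t}_*)|=e^{O(n)}\Lambda_n^2.
\]

As a function of one variable $t_a\in\Delta_j$, $\Theta$ is the product of a polynomial of degree at most $2n$ and a function $h$. This function is holomorphic in a fixed neighborhood of $\Delta_j$ and satisfies $C^{-n}\le|h|\le C^n$ there. By Bernstein's theorem, some polynomial of degree $O(n)$ has modulus between $|h|/2$ and $2|h|$ on $\Delta_j$.

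Since $\sigma_j\in{\bf Reg}$ has support $\Delta_j$, polynomials of degree $O(n)$ satisfy $\max_{\Delta_j}|P|\le e^{o(n)}\int|P|\,d\sigma_j$. The $L^2$ form of this inequality is in \cite[Section 3.2]{ST}, and it implies the $L^1$ form because $\|P\|_2^2\le\|P\|_\infty\|P\|_1$. Applying it to the $n$ variables in turn, we obtain $\int|\Theta|\,d\sigma^{\bf n}\ge e^{-o(n^2)}|\Theta({\bf t}_*)|$.

We have shown that $\sum_{k<n}\log(1/s_k)=w_rn^2/2+o(n^2)$. The terms of this sum are nondecreasing, so $\log(1/s_n)/n\to w_r$. \hfill$\Box$

{\bf Proof of Theorem \ref{ang}.} By (\ref{aak}) and Theorem \ref{sing},
\[
e^{-w}\le\liminf_n\rho_n^{1/n}\le\limsup_n\rho_n^{1/n}\le e^{-w_r}
\]
for all $r<1$ close to $1$. Now let $r\to1$. \hfill$\Box$

\section{Comments on Lemma \ref{harm}}\label{s4}

In \cite[Theorem 2.2]{KS} the Dirichlet problem is solved for ordinary maps into a complete CAT(0) space. The same argument works for sections. The competing class is not empty, since it contains $\omega^*$. If $\omega$ and $\omega'$ are two competitors, their pointwise midpoint $\omega''$ is again one. The local convexity inequality used in that proof integrates over $\Omega_\nu$ to
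\[
2\En(\omega'')\le\En(\omega)+\En(\omega')-\frac1{4\pi}\int_{\Omega_\nu}|\nabla d(\omega,\omega')|^2.
\]
Since $d(\omega,\omega')\in W^{1,2}_0(\Omega_\nu)$, Poincar\'e's inequality shows that a minimizing sequence is a Cauchy sequence in $L^2$. Its limit $\omega^\nu$ is a section. The distances to $\omega^*$ are bounded in $W_0^{1,2}$, so $d(\omega^\nu,\omega^*)\in W_0^{1,2}$. The energy is lower semicontinuous \cite[Theorem 1.6.1]{KS}, so $\omega^\nu$ is a minimizer.

Over a small disk, $\omega^\nu$ is an ordinary energy minimizing map into $\B$. It is therefore locally Lipschitz \cite[Theorem 2.4.6]{KS}.

Theorem 1.1 of \cite{BDM} concerns a harmonic map from a Lipschitz Riemannian domain into a Euclidean building, not necessarily locally finite. It states that the points having no neighborhood mapped into a single apartment form a closed set of Hausdorff codimension at least $2$. Applied on small disks, it gives the set $\Sigma$.

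The apartments in that theorem are flats of dimension $N-1$, and in $\B$ every such flat comes from a basis. Indeed, its boundary at infinity is an apartment of the Tits building, and a flat of maximal dimension is determined by its boundary \cite{KL}. Where $\omega^\nu$ takes values in one apartment, it minimizes the Euclidean energy, so its coordinates are harmonic.

Finally, let $b\in\B$. The distance to $b$ is a convex function on each apartment, so $d(\omega^\nu,b)$ is subharmonic away from $\Sigma$. It is also locally Lipschitz, and Lemma \ref{remov} shows that it is subharmonic everywhere.

\begin{thebibliography}{99}

\bibitem{BSY} L. Baratchart, H. Stahl, and M. Yattselev, \emph{$n$-th root optimal rational approximants to functions with polar singular set}, arXiv:2405.16308.

\bibitem{BLM} M. Bello-Hern\'andez, G. L\'opez Lagomasino, and J. M\'{\i}nguez-Ceniceros, \emph{Fourier-Pad\'e approximants for Angelesco systems}, arXiv:math/0510611.

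\bibitem{BHS} S. V. Borodachov, D. P. Hardin, and E. B. Saff, \emph{Discrete Energy on Rectifiable Sets}, Springer, 2019.

\bibitem{BDM} C. Breiner, B. K. Dees, and C. Mese, \emph{Harmonic maps into Euclidean buildings and non-Archimedean superrigidity}, arXiv:2408.02783.

\bibitem{Don} S. K. Donaldson, \emph{Boundary value problems for Yang-Mills fields}, J. Geom. Phys. 8 (1992), 89--122.

\bibitem{Gon} A. A. Gonchar, \emph{On the speed of rational approximation of some analytic functions}, Math. USSR Sb. 34 (1978), 131--145.

\bibitem{GR81} A. A. Gonchar and E. A. Rakhmanov, \emph{On the convergence of simultaneous Pad\'e approximants for systems of functions of Markov type}, Trudy Mat. Inst. Steklov. 157 (1981), 31--48.

\bibitem{GR87} A. A. Gonchar and E. A. Rakhmanov, \emph{Equilibrium distributions and degree of rational approximation of analytic functions}, Math. USSR Sb. 62 (1989), 305--348.

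\bibitem{GS} M. Gromov and R. Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES 76 (1992), 165--246.

\bibitem{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, Springer, 1990.

\bibitem{KNPS} L. Katzarkov, A. Noll, P. Pandit, and C. Simpson, \emph{Harmonic maps to buildings and singular perturbation theory}, Comm. Math. Phys. 336 (2015), 853--903.

\bibitem{KL} B. Kleiner and B. Leeb, \emph{Rigidity of quasi-isometries for symmetric spaces and Euclidean buildings}, Publ. Math. IH\'ES 86 (1997), 115--197.

\bibitem{KS} N. J. Korevaar and R. M. Schoen, \emph{Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. 1 (1993), 561--659.

\bibitem{Par} O. G. Parfenov, \emph{Estimates of the singular numbers of the Carleson imbedding operator}, Mat. Sb. 131 (1986), 501--518.

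\bibitem{Parr} A. Parreau, \emph{Immeubles affines: construction par les normes et \'etude des isom\'etries}, Contemp. Math. 262 (2000), 263--302.

\bibitem{Pel} V. V. Peller, \emph{Hankel Operators and Their Applications}, Springer, 2003.

\bibitem{Pro} V. A. Prokhorov, \emph{Rational approximation of analytic functions}, Russian Acad. Sci. Sb. Math. 78 (1994), 139--164.

\bibitem{Rak} E. A. Rakhmanov, \emph{The Gonchar-Stahl $\rho^2$-theorem and associated directions in the theory of rational approximations of analytic functions}, Sb. Math. 207 (2016), 1236--1266.

\bibitem{St} H. Stahl, \emph{Orthogonal polynomials with complex-valued weight function I, II}, Constr. Approx. 2 (1986), 225--251.

\bibitem{ST} H. Stahl and V. Totik, \emph{General Orthogonal Polynomials}, Cambridge University Press, 1992.

\bibitem{WM} N. Wiener and P. Masani, \emph{The prediction theory of multivariate stochastic processes I}, Acta Math. 98 (1957), 111--150.

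\end{thebibliography}

\end{document}
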